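\documentclass{amsart}
\usepackage{amssymb,amsmath}

\newcommand{\C}{\mathbb C}
\newcommand{\Z}{\mathbb Z}
\newcommand{\T}{\otimes}
\newcommand{\ld}{\ldots}
\newcommand{\ov}{\overline}
\newcommand{\veps}{\varepsilon}
\newcommand{\Ob}{\mathcal O}
\newcommand{\p}{\mathfrak p}
\newcommand{\fb}{\mathfrak b}
\newcommand{\fu}{\mathfrak u}
\newcommand{\fl}{\mathfrak l}
\newcommand{\fq}{\mathfrak q}
\newcommand{\ft}{\mathfrak t}
\newcommand{\fL}{\mathfrak L}
\newcommand{\fP}{\mathfrak P}
\newcommand{\slt}{\mathfrak{sl}_2}
\newcommand{\U}{\mathrm U}
\DeclareMathOperator{\tr}{tr}
\DeclareMathOperator{\rk}{rk}
\DeclareMathOperator{\Pf}{Pf}
\DeclareMathOperator{\Hom}{Hom}

\newtheorem*{theorem*}{Theorem}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{opr}{Definition}[section]
\newtheorem{utv}{Statement}[section]
\newtheorem{lem}{Lemma}[section]
\newtheorem{prop}{Proposition}[section]
\newtheorem{cor}{Corollary}[section]
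\newtheorem{rem}{Remark}[section]

\begin{document}
\title[Nilpotent orbits and the fusion products]
{Nilpotent orbits and the fusion products.\\ The orthogonal and symplectic cases.}
\author{Claude}
\date{Autonomous unpublished manuscript}
\begin{abstract}
We find generators of the ideal of the closure of an arbitrary nilpotent
conjugacy class of an orthogonal or symplectic group, both in the Lie algebra
and in the space of self-adjoint operators. Apart from the traces, the
generators are the defining relations of two $\slt$ fusion products, written
for currents in a fermionic space. We also derive a consequence for the jets of
symmetric and Pfaffian determinantal varieties.
\end{abstract}
\maketitle

\section*{Introduction}
Let $V$ be an $m$-dimensional complex vector space with a nondegenerate form
such that $(v,v')=\veps(v',v)$, $\veps=\pm1$. Let $G=G(V)$ be the full isometry
group, ${\rm O}(V)$ or ${\rm Sp}(V)$. For $\eta=\pm1$ put
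$$\p=\p(V)=\{T\in{\rm End}\,V:\ (Tv,v')=\eta(v,Tv')\}.$$
For $\eta=-1$ this is the Lie algebra of $G$, and for $\eta=1$ it is the space
of self-adjoint operators. Let $\Ob\subset\p$ be a nilpotent $G$-orbit. We
solve the problem of finding generators of the ideal $I(\Ob)$ of all
polynomials vanishing on $\Ob$.

For ${\rm GL}_m$ the problem was studied in \cite{DP,T,ES} and solved by Weyman
\cite{W1}. The equations, proposed by Tanisaki, are divisibility conditions on
the minors of $z-T$. In the orthogonal and symplectic Lie algebras generators
were found for special orbits. These include the regular orbit \cite{Ko}, the
minimal one (Kostant), the subregular one \cite{B}, the cases treated in
\cite[Ch.~8]{W2}, and the family of Richardson orbits of Johnson and Sommers
\cite{JS}. For self-adjoint operators the regular orbit is treated in
\cite{KR}, and normality is studied in \cite{O,Tr}. We know of no earlier
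answer valid for all classes in any of the four cases. Note that $\ov\Ob$ is
often not normal \cite{KP,Tr}.

Let us state the result. Consider the bilinear forms
$\beta_k(v,v')=(T^kv,v')$. Let $k_0<k_1<\ld$ be those $k\ge0$ for which
$\veps\eta^k=-1$, so that $\beta_k$ is skew. We call them the skew exponents.
Put
$$\beta(z)=\sum_{k\ge0}\beta_kz^{-k-1},\qquad
\omega(z)=\sum_{j\ge0}\beta_{k_j}z^{-j-1}.$$
Let $\rho_k$ be the rank of $T^k$ for $T\in\Ob$, and put
$$a_j=\rho_j-\rho_{j+1},\qquad b_j=\tfrac12(\rho_{k_j}-\rho_{k_{j+1}}).$$

\begin{theorem*}
The ideal $I(\Ob)$ is generated by
\begin{enumerate}
\item[(T)] the traces $\tr T^k$, $k\ge1$;
\item[(M)] the coefficients of $z^{-p}$, $p>\sum_j\min(s,a_j)$, in the
$s\times s$ minors of $\beta(z)$, $s\ge1$;
\item[(P)] the coefficients of $z^{-p}$, $p>\sum_j\min(s,b_j)$, in the
$2s\times2s$ Pfaffians of $\omega(z)$, $s\ge1$.
\end{enumerate}
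For $(\veps,\eta)=(1,1)$ there are no skew exponents and {\rm(P)} is absent.
For $(\veps,\eta)=(-1,1)$ we omit {\rm(M)}.
\end{theorem*}

The generating set is not claimed to be minimal. If the Jordan type is very
even, then the class $\Ob\subset\mathfrak o(V)$ is a union of two
${\rm SO}(V)$-orbits, and the theorem gives the ideal of this union. Every other
nilpotent orbit of the adjoint group is a single class.

The method comes from E.~Feigin's paper \cite{F} and the papers
\cite{FF1,FF2} which it continues. There a fusion product is defined by
conditions on the powers of one current. It is realized inside a tensor product
of fermionic spaces as the module generated by a product of extremal vectors.
Its dual is the space of sections of a line bundle on a Schubert variety, which
is a tower of bundles with smaller Schubert varieties as fibers. We apply this
scheme to the module
$$\bigl(\C[\ov\Ob]\T\Lambda(V^*\T E)\bigr)^G,$$
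where $E$ is an auxiliary space. Each Jordan block gives one extremal vector,
and the conditions (M), (P) are the fusion relations. Passing to the fiber of
the tower removes the first column of the Young diagram.

The removal of a column by a pair of adjoint maps is due to Kraft and Procesi
\cite{KP}. The form of (M) goes back to \cite{T}. A link between fusion
products and nilpotent classes of ${\rm GL}_m$ appears in \cite{FL,Ke}, and
induction through parabolic subalgebras was applied to fusion products by Naoi
\cite{N}.

The plan of the paper is as follows.

Section 1 collects the notation and the known results which we use.

In Section 2 we write the equations in terms of currents and study their
contractions (Lemma \ref{contr}).

Section 3 contains the fermionic realization (Proposition \ref{univ}).

In Section 4 we express $I(\Ob)$ through the ideal of a smaller class
(Proposition \ref{column}).

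Section 5 completes the proof of the theorem (Theorem \ref{main}).

In Section 6 we treat self-adjoint operators and jets (Corollaries \ref{flat}
and \ref{jets}).

Section 7 discusses examples.

\section{Preliminaries}
We write $[h]_p$ for the coefficient of $z^{-p}$ in a series $h(z)$. We say that
$h$ has pole order at most $p$ if $[h]_{p'}=0$ for all $p'>p$. For a sequence
$a=(a_0,a_1,\ld)$ of nonnegative integers, almost all zero, put
$$a(s)=\sum_j\min(s,a_j),\qquad |a|=\sum_ja_j,\qquad a^+=(a_1,a_2,\ld).$$
A series $h(z)=\sum_{j\ge0}h_jz^{-j-1}$ over a commutative ring satisfies the
\emph{fusion relations} for $a$ if $h(z)^s$ has pole order at most $a(s)$ for
all $s\ge1$. These are the defining relations of the fusion product of the
$\slt$ modules $\C^{a_0+1},\C^{a_1+1},\ld$, with $h_j$ acting as $e\T t^j$
\cite{FF1}.

\begin{lem}\label{shift}
If $h(z)$ satisfies the fusion relations for $a$, then the series
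$h^+(z)=zh(z)-h_0$ satisfies them for $a^+$.
\end{lem}
\begin{proof}
The power $h^+(z)^s$ is a combination of the series $h_0^{s-i}z^ih(z)^i$,
$0\le i\le s$. Their pole orders are at most $a(i)-i\le a^+(i)\le a^+(s)$.
\end{proof}

Choose bases $f_\alpha$, $f^\alpha$ of $V$ with
$(f_\alpha,f^\gamma)=\delta_{\alpha\gamma}$. To \emph{contract} a multilinear
form on $V$ means to insert $\sum_\alpha f_\alpha\T f^\alpha$ into two of its
slots. We use the fundamental theorems of invariant theory \cite{We}.

\begin{utv}\label{weyl}
$1.$ The $G(V)$-invariant multilinear forms on $V$ are spanned by products of
pairings.

$2.$ The invariants of several vectors $y_i\in V$ are generated by the pairings
$(y_i,y_j)$. The ideal of relations is generated by the minors of size $m+1$ of
the Gram matrix if $\veps=1$, and by its Pfaffians of size $m+2$ if $\veps=-1$.
\end{utv}

In particular, the invariants of $T\in\p$ and of several commuting or
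anticommuting vectors $y_i$ are generated by $\tr T^k$ and $(T^ky_i,y_j)$.

We also use the classical normal form of a nilpotent $T_0\in\p$
(see \cite{KP,O}). There are spaces $U_k$ with nondegenerate forms $(\,,)_k$ of
sign $\veps\eta^{k-1}$ such that
\begin{equation}\label{normal}
V=\bigoplus_{k=1}^nU_k\T\C[t]/t^k,\qquad T_0=t,\qquad
(ut^i,u't^j)=\eta^i(u,u')_k\,\delta_{i+j,k-1},
\end{equation}
and the sum is orthogonal. Thus $\Ob$ is determined by the Jordan type, and the
ideal $I(\Ob)$ is homogeneous.

Finally, let $\fb$ be a Borel subalgebra of an affine Kac--Moody algebra. The
\emph{generalized Demazure modules} are the $\fb$-submodules of tensor products
of integrable highest weight modules which are obtained from $\C$ by two
operations. The first is $D\mapsto v\T D$, where $v$ is a highest weight vector.
The second is $D\mapsto\U(\fP)D$, where $\fP\supset\fb$ is a minimal parabolic
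subalgebra. A sequence of such operations also defines a Bott--Samelson variety
with a line bundle.

\begin{utv}[Lakshmibai--Littelmann--Magyar {\cite[Theorem 6]{LLM}}]\label{llm}
A generalized Demazure module is dual to the space of sections of the
corresponding line bundle.
\end{utv}

The paper \cite{LLM} is written for reductive groups, and its results hold for
symmetrizable Kac--Moody algebras as well (see \cite{N} for their use in the
affine case).

\begin{cor}\label{frob}
Let $D$ be a generalized Demazure module and $\fP\supset\fb$ a parabolic
subalgebra of finite type. Then $\U(\fP)D$ is a generalized Demazure module. If
a finite-dimensional weight $\fP$-module $N$ is generated by a $\fb$-submodule
isomorphic to $D$, then $\dim N\le\dim\U(\fP)D$.
\end{cor}
\begin{proof}
Let $P\supset B$ be the corresponding groups. Apply the second operation along
a reduced word of the longest element in the Weyl group of $P$. The result is
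$\U(\fP)D$. The Bott--Samelson variety of this word maps birationally onto
$P/B$. So Statement \ref{llm}, applied to $D$ and to $\U(\fP)D$, gives
$$(\U(\fP)D)^*\simeq H^0(P/B,\,P\times_BD^*).$$
The space $N^*$ maps to the right hand side by $\xi\mapsto(g\mapsto\xi\circ g|_D)$.
This map is injective because $D$ generates $N$.
\end{proof}

\section{The equations}
Consider the following multilinear forms on $V$, depending equivariantly on $T$:
\begin{align*}
M_s(z)(v_1,\ld,v_s;w_1,\ld,w_s)&=\det\bigl[\beta(z)(v_i,w_j)\bigr],\\
P_s(z)(v_1,\ld,v_{2s})&=\Pf\bigl[\omega(z)(v_i,v_j)\bigr].
\end{align*}
We put $M_0=P_0=1$.

\begin{opr}
The ideal $J(\Ob)\subset\C[\p]$ is generated by the traces $\tr T^k$, $k\ge1$,
by the values of $[M_s]_p$ with $p>a(s)$, and by the values of $[P_s]_p$ with
$p>b(s)$. The forms $M_s$ are omitted for $(\veps,\eta)=(-1,1)$, and the forms
$P_s$ for $(\veps,\eta)=(1,1)$.
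\end{opr}

Note that $|a|=m$, and that $|b|=m/2$ if $\veps=-1$.

Let $E$ be a vector space of dimension $d\ge4$, and let
$F(V)=\Lambda(V^*\T E)$. Let $f_\alpha^*$ be the basis of $V^*$ dual to
$f_\alpha$. For $x,y\in E$ define
$$e_k(x,y)=\sum_{\alpha,\gamma}\beta_k(f_\alpha,f_\gamma)\,
(f_\alpha^*\T x)\wedge(f_\gamma^*\T y)\in\C[\p]\T F(V).$$
These elements are even, so they commute. Fix linearly independent $x,y$ and
form two currents
$$e(z)=\sum_ke_k(x,y)z^{-k-1},\qquad
\tilde e(z)=\sum_je_{k_j}(x,x)z^{-j-1}.$$
Up to nonzero constants, the coordinates of $e(z)^s$ in $F(V)$ are the minors
$M_s(z)$, and those of $\tilde e(z)^s$ are the Pfaffians $P_s(z)$. Hence
\emph{the equations {\rm(M)} and {\rm(P)} are the fusion relations for $e(z)$
with the sequence $a$ and for $\tilde e(z)$ with the sequence $b$}.

\begin{lem}\label{vanish}
$J(\Ob)\subset I(\Ob)$.
\end{lem}
\begin{proof}
Let $T\in\Ob$ have Jordan blocks of sizes $\lambda_1\ge\lambda_2\ge\ld$. By
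Jacobi's formula, every minor of $(z-T)^{-1}$ inside one block of size $k$ has
pole order at most $k$. A nonzero minor of size $s$ is a product of minors from
at most $s$ blocks. So its pole order is at most
$\lambda_1+\ld+\lambda_s=a(s)$. This proves (M).

The form $\beta_{k_0}$ is nondegenerate on $\ov V=V/\ker T^{k_0}$. We have
$\omega(z)=\beta_{k_0}((z-S)^{-1}\cdot,\cdot)$, where $S=T^{k_1-k_0}$. The rank
of $S^j$ on $\ov V$ is $\rho_{k_j}$. By the previous paragraph, the minors of
size $2s$ of $\omega(z)$ have pole order at most $\sum_j\min(2s,2b_j)=2b(s)$.
The square of a value of $P_s(z)$ is such a minor. This proves (P).
\end{proof}

Denote by $\ft$ the ideal generated by the traces. We call $[M_s]_p$, $p>a(s)$,
\emph{essential} if $a(s)<m$. We call $[P_s]_p$, $p>b(s)$, \emph{essential} if
either $\veps=1$ or $b(s)<m/2$. Only the forms occurring in the definition of
$J(\Ob)$ are considered.

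\begin{lem}\label{ess}
The ideal $J(\Ob)$ is generated by $\ft$ and the values of the essential forms.
\end{lem}
\begin{proof}
Modulo $\ft$ we have $\det(z-T)=z^m$. By Jacobi's formula all minors of
$(z-T)^{-1}$ then have pole order at most $m$.

Let $\veps=-1$. Then $k_0=0$ and $\omega(z)=((z-S)^{-1}\cdot,\cdot)$, where
$S=T^{k_1}$ is self-adjoint. The matrix of $\omega(z)$ is the inverse of a skew
matrix $Q(z)$ linear in $z$. Up to a constant, $\Pf Q(z)$ is the monic square
root of $\det(z-S)$. A monic square root is unique over any $\C$-algebra, so
this root equals $z^{m/2}$ modulo $\ft$. Each Pfaffian of $Q(z)^{-1}$ is, up to
sign, the complementary Pfaffian of $Q(z)$ divided by $\Pf Q(z)$. So modulo
$\ft$ its pole order is at most $m/2$.
\end{proof}

\begin{lem}\label{contr}
Modulo forms with values in $\ft$, any contraction of an essential form is a
linear combination of essential forms with permuted arguments.
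\end{lem}
\begin{proof}
Put $R=(z-T)^{-1}$. Then $R^2=-\partial_zR$, and $\tr R=m/z$ modulo $\ft$.

First contract a slot $v_i$ of $M_s$ with a slot $w_j$. We may assume $i=j=s$.
Let $C_{ij}$ be the cofactors of the determinant $M_{s-1}$. Expansion along the
last row and the last column gives
\begin{equation}\label{c1}
\tr R\cdot M_{s-1}-\sum_{i,j<s}C_{ij}\,(R^2v_i,w_j)=(\tr R+\partial_z)M_{s-1}.
\end{equation}

Now contract two slots $v_i$. The result is zero if $\veps=1$, since $M_s$ is
alternating in these slots. It remains to consider $\veps=\eta=-1$. Here the
adjoint of $R$ is $R^*=(z+T)^{-1}$, and $RR^*=(R+R^*)/2z$. Therefore
$$\sum_\alpha(Rf_\alpha,w)(Rf^\alpha,w')=\pm(RR^*w,w')
=\pm\frac1{2z}\bigl((Rw,w')-(Rw',w)\bigr).$$
By the Laplace expansion along the two contracted rows, the contraction is a
constant multiple of the alternation in $w_1,\ld,w_s$ of
$$z^{-1}(Rw_1,w_2)\,M_{s-2}(v_1,\ld,v_{s-2};w_3,\ld,w_s).$$
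Thus it is a constant multiple of
\begin{equation}\label{c2}
z^{-1}\sum_j(-1)^jM_{s-1}(w_j,v_1,\ld,v_{s-2};w_1,\ld,\widehat{w_j},\ld,w_s).
\end{equation}
The case of two slots $w_j$ is symmetric to this one.

A contraction of $P_s$ vanishes if $\veps=1$. Let $\veps=-1$, and put
$R_S=(z-S)^{-1}$ with $S=T^{k_1}$. Write $\omega_{ij}=\omega(v_i,v_j)$. We have
\begin{multline*}
P_s(v_1,\ld,v_{2s-2},u,u')=\omega(u,u')P_{s-1}\\
+\sum_{i<j}\frac{\partial P_{s-1}}{\partial\omega_{ij}}
\bigl(\omega(v_i,u')\omega(v_j,u)-\omega(v_i,u)\omega(v_j,u')\bigr).
\end{multline*}
Substitute $u=f_\alpha$, $u'=f^\alpha$ and sum over $\alpha$. Since $R_S$ is
self-adjoint, the last bracket becomes $-2(R_S^2v_i,v_j)=2\partial_z\omega_{ij}$.
So the contraction equals
\begin{equation}\label{c3}
(\tr R_S+2\partial_z)P_{s-1}.
\end{equation}

Formulas \eqref{c1}--\eqref{c3} show that, modulo $\ft$, a contraction of
$[M_s]_p$ or $[P_s]_p$ is a combination of the forms $[M_{s-1}]_{p-1}$ or
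$[P_{s-1}]_{p-1}$ respectively. If $a(s)<|a|$, then some $a_j$ exceeds $s$, and
so $a(s-1)<a(s)$. Hence $p>a(s)$ implies $p-1>a(s-1)$. Thus $[M_{s-1}]_{p-1}$ is
essential, or zero if $s=1$. The same argument applies to $b$ when $\veps=-1$.
\end{proof}

\section{The fermionic realization}
Endow $H=E\oplus E^*$ with the standard form $\langle\,,\rangle$ of sign $\veps$
for which $E$ and $E^*$ are isotropic. Put
$$\fL=\bigoplus_{k\in\Z}L_kt^k,\qquad
L_k=\{x\in\mathfrak{sl}(H):\ \langle xh,h'\rangle+\eta^k\langle h,xh'\rangle=0\}.$$
Adding a central element and the derivation $\partial=t\,d/dt$, we obtain an
affine Kac--Moody algebra $\widehat\fL$ \cite[Ch.~7, 8]{Kac}. It has type
$D_d^{(1)}$ or $C_d^{(1)}$ if $\eta=1$, and type $A_{2d-1}^{(2)}$ if $\eta=-1$.
Its Cartan subalgebra $\widehat{\mathfrak h}$ is spanned by the two added
elements and the diagonal matrices of $\mathfrak{gl}(E)\subset L_0$.

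Let $\varpi\in L_0$ act by $1/2$ on $E$ and by $-1/2$ on $E^*$. Write
$\fL=\fu\oplus\fl\oplus\fu^*$, where ${\rm ad}\,\varpi$ has the eigenvalues
$1,0,-1$ respectively. A subscript will indicate the degree in $t$. The
subalgebra $\fu$ is abelian. For $k\ge0$ put
$$\fq_k=\widehat{\mathfrak h}+\fl_{\ge0}+\fu^*_{\ge-k},\qquad
\fP_k=\fu_{\ge k}\oplus\fq_k.$$
The algebra $\fP_k$ is the sum of the nonnegative eigenspaces of
$\partial-k\varpi$, so it is a parabolic subalgebra of finite type. The same
holds for $\fP_k\cap\fP_{k+1}$, which is defined by
$\partial-(k+\frac12)\varpi$. All Borel subalgebras below are assumed to contain
$\widehat{\mathfrak h}$.

Fix $T_0\in\Ob$ and a decomposition \eqref{normal}. The space
$U_k\T H\T\C[t,t^{-1}]$ carries the symmetric form
$$(u\T ht^i,u'\T h't^j)=\eta^i(u,u')_k\langle h,h'\rangle\,\delta_{i+j,k-1},$$
and $\fL$ preserves this form. Let $\mathcal F_k$ be the Fock module of its
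Clifford algebra, generated by a vector $v(k)$ which is killed by the Lagrangian
subspace
$$U_k\T\bigl(t^kE[t]\oplus E^*[t]\bigr).$$
By the spin construction \cite{KaP}, $\mathcal F_k$ is an integrable
$\widehat\fL$ module. The algebra $\fP_k$ preserves this Lagrangian subspace,
and hence the line $\C v(k)$. So $v(k)$ is a highest weight vector for any Borel
subalgebra of $\fP_k$, and $\fu_{\ge k}v(k)=0$.

Following \cite[formula (1)]{F}, we consider the modules generated by products
of these vectors:
\begin{align*}
D_k&=\U(\fu_{\ge k})\cdot\bigl(v(k)\T\ld\T v(n)\bigr),\qquad 1\le k\le n,\\
D_0&=\U(\fu_{\ge0})\cdot\bigl(v(1)\T\ld\T v(n)\bigr).
\end{align*}

\begin{prop}\label{univ}
The space $D_0$ is a $\fP_0$-module and $D_1$ is a $\fP_1$-module. Suppose that
a finite-dimensional weight $\fP_0$-module $N$ is generated by a
$\fP_0\cap\fP_1$-submodule isomorphic to $D_1$. Then $\dim N\le\dim D_0$.
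\end{prop}
\begin{proof}
For $j\ge k$ the line $\C v(j)$ is $\fq_k$-stable. By the
Poincar\'e--Birkhoff--Witt theorem, $D_k$ is a $\fP_k$-module, and
$$D_n=\C v(n),\qquad D_k=v(k)\T\U(\fP_k)D_{k+1}\quad(1\le k<n),\qquad
D_0=\U(\fP_0)D_1.$$
We claim that for $k\ge1$ the module $D_k$ is a generalized Demazure module for
every Borel subalgebra of $\fP_k$. This is clear for $k=n$. Suppose it holds for
$k+1$. By Corollary \ref{frob} it holds for $D_k$ and a Borel subalgebra of
$\fP_k\cap\fP_{k+1}$. The other Borel subalgebras of $\fP_k$ are conjugate to
this one under the Levi subgroup, which preserves $D_k$. This proves the claim.
Now apply Corollary \ref{frob} to $D=D_1$ and $\fP=\fP_0$.
\end{proof}

We now relate $D_0$ to the orbit. The space $V\T H$ has a symmetric form. After
the identification $V\simeq V^*$, its spin module is $F(V)$. For $T\in\p$ the
map $xt^k\mapsto T^k\T x$ is a homomorphism
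$\fL_{\ge0}\to\mathfrak{so}(V\T H)$. We obtain a $\C[\p]$-linear action of
$\fL_{\ge0}$ on $\C[\p]\T F(V)$, which commutes with $G$. In this action:
\begin{itemize}
\item $\fu_k$ acts by multiplication by the span of the elements $e_k(x,y)$;
\item $\fu^*_{\ge0}$ kills $1$;
\item an element of $\fl_k$ multiplies $1$ by a constant multiple of $\tr T^k$.
\end{itemize}

Set $T=T_0$. The vectors of $\mathcal F_1\T\ld\T\mathcal F_n$ killed by all the
spaces $U_k\T t^kH[t]$ form the spin module of
$\bigoplus_kU_k\T H[t]/t^k=V\T H$. So they form a copy of $F(V)$, in which
$1=v(1)\T\ld\T v(n)$. This subspace is $\fL_{\ge0}$-stable. The two actions of
$\fL_{\ge0}$ on it have the same commutators with the Clifford generators, so
they differ by a character. Since $\fL_{\ge0}$ is perfect, they coincide. Hence
\begin{equation}\label{D01}
\begin{split}
D_0&=\text{the subalgebra of $F(V)$ generated by } e_k(x,y)|_{T=T_0},\ k\ge0,\\
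D_1&=\text{the subalgebra of $F(V)$ generated by } e_k(x,y)|_{T=T_0},\ k\ge1.
\end{split}
\end{equation}

Let $K$ be a homogeneous $G$-stable ideal with $\ft\subset K\subset I(\Ob)$.
Define
$$N(K)=\bigl(\C[\p]/K\T F(V)\bigr)^G.$$
By Statement \ref{weyl} this algebra is generated by the elements $e_k(x,y)$.
Let the central element act on $N(K)$ by the same scalar as on $D_0$. Let
$\partial$ act by the degree in $T$ plus its eigenvalue on
$v(1)\T\ld\T v(n)$. Then $N(K)$ is a weight $\fP_0$-module generated by $1$, and
the line $\C\cdot1$ is $\fq_0$-stable. Evaluation at $T_0$ is a surjection of
$\fP_0$-modules
\begin{equation}\label{ev}
{\rm ev}:N(K)\to D_0.
\end{equation}

\begin{lem}\label{detect}
If \eqref{ev} is injective for all large $d$, then $K=I(\Ob)$.
\end{lem}
\begin{proof}
The kernel of \eqref{ev} contains $(I(\Ob)/K\T F(V))^G$. Every irreducible
representation of $G$ occurs in some $(V^*)^{\T j}$, and this tensor power is a
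direct summand of $F(V)$ for $d\ge j$. So the $G$-module $I(\Ob)/K$ is zero.
\end{proof}

\section{Removal of the first column}
Put $W=T_0V$, with the form $(T_0v,T_0v')_W=(T_0v,v')$. It is nondegenerate of
sign $\veps\eta$. We use the same $\eta$ for $W$ as for $V$, and mark the
objects attached to $W$ by a prime.

For $X\in\Hom(V,W)$ define $X^*$ by $(X^*w,v)=(w,Xv)_W$. Then $T=X^*X$ lies in
$\p(V)$ and $T'=XX^*$ lies in $\p(W)$. We have
\begin{equation}\label{key}
\beta'_k(Xv,Xv')=\beta_{k+1}(v,v'),\qquad \tr (T')^{k+1}=\tr T^{k+1}
\qquad(k\ge0).
\end{equation}
Let $X_0:V\to W$ be the map given by $T_0$. Then $X_0^*$ is the inclusion, so
$X_0^*X_0=T_0$ and $X_0X_0^*=T_0|_W$. Let $\Ob'$ be the $G(W)$-orbit of
$T'_0=T_0|_W$. Its ranks are $\rho'_k=\rho_{k+1}$.

Denote by $\mathcal J\subset\C[\Hom(V,W)]$ the ideal generated by the functions
$g(XX^*)$, $g\in I(\Ob')$.

\begin{prop}\label{column}
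$I(\Ob)=\{h\in\C[\p(V)]:\ h(X^*X)\in\mathcal J\}$.
\end{prop}
\begin{proof}
Denote the right hand side by $K$. It is a homogeneous $G$-stable ideal. It is
contained in $I(\Ob)$, because $\mathcal J$ vanishes at $X_0$. By \eqref{key} it
contains the traces and the entries of $T^n$. Hence the algebra $N=N(K)$ is
generated by finitely many commuting nilpotent elements, and it is
finite-dimensional.

Put $N_1=\U(\fu_{\ge1})\cdot1\subset N$. This is a module over
$\fP_0\cap\fP_1=\fu_{\ge1}\oplus\fq_0$, and it generates $N$. By \eqref{D01} we
have ${\rm ev}(N_1)=D_1$. Let us show that ${\rm ev}$ is injective on $N_1$.

Let $\phi$ be a polynomial in the elements $e_k(x,y)$, $k\ge1$, with
$\phi(T_0)=0$. Let $\phi'\in\C[\p(W)]\T F(W)$ be the same polynomial in the
elements $e'_{k-1}(x,y)$. Pullback along $X$ is an algebra homomorphism
$X^\vee:F(W)\to F(V)$, and \eqref{key} gives
$$\phi(X^*X)=X^\vee\phi'(XX^*).$$
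Since $X_0$ is surjective, $X_0^\vee$ is injective. So $\phi'(T_0')=0$. The
element $\phi'$ is $G(W)$-invariant, hence all its coordinates lie in $I(\Ob')$.
By the displayed identity all coordinates of $\phi$ lie in $K$. Thus $\phi=0$
in $N$.

We have shown that $N_1\simeq D_1$. Proposition \ref{univ} gives
$\dim N\le\dim D_0$, so the surjection \eqref{ev} is an isomorphism. It remains
to apply Lemma \ref{detect}.
\end{proof}

\begin{rem}
For $\eta=-1$ Proposition \ref{column} can also be deduced from
\cite[Theorem 5.3]{KP}, which presents $\ov\Ob$ as a quotient of a reduced
complete intersection. The fermionic proof covers all four cases and does not
use a complete intersection.
\end{rem}

\section{The ideal of a nilpotent class}
\begin{theorem}\label{main}
$I(\Ob)=J(\Ob)$.
\end{theorem}
\begin{proof}
We use induction on $\dim V$, the case $V=0$ being trivial. Since
$\dim W<\dim V$, we may assume that $I(\Ob')=J(\Ob')$. Note that each of the
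families (M), (P) is present for $W$ exactly when it is present for $V$. By
Lemma \ref{vanish} we only need to prove that $I(\Ob)\subset J(\Ob)$.

Put $A=\C[\Hom(V,W)]$. The form $(X^*Xv,v')=(Xv,Xv')_W$ is a Gram matrix. So by
Statement \ref{weyl} the homomorphism
$$\pi:\C[\p(V)]\to A^{G(W)},\qquad h\mapsto h(X^*X),$$
is surjective. By Proposition \ref{column} it suffices to show that
\begin{equation}\label{goal}
\ker\pi\subset J(\Ob),\qquad \mathcal J^{G(W)}\subset\pi(J(\Ob)).
\end{equation}

\emph{Step 1.} By \eqref{key} the series $\beta'(z)$ and $\omega'(z)$, pulled
back along $X$, are expressed through $T$. The series $\beta'(z)$ becomes
$\beta^+(z)$, and $a'=a^+$. The numbers $k'_j+1$ are the positive skew exponents
of $V$. So for $\veps=1$ the series $\omega'(z)$ becomes $\omega(z)$, and
$b'=b$. For $\veps=-1$ it becomes $\omega^+(z)$, and $b'=b^+$.

Denote by $M_s^X(z)$ and $P_s^X(z)$ the minors and the Pfaffians of these
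pulled back series, regarded as series over $\C[\p(V)]$. Apply Lemma \ref{shift}
to the currents $e(z)$ and $\tilde e(z)$ in the even part of
$\C[\p]/J(\Ob)\T F(V)$. For each family which is present we get:
\begin{equation}\label{pull}
\begin{split}
&\text{the values of $[M_s^X]_p$ lie in $J(\Ob)$ for $p>a'(s)$},\\
&\text{the values of $[P_s^X]_p$ lie in $J(\Ob)$ for $p>b'(s)$}.
\end{split}
\end{equation}

\emph{Step 2.} Suppose that $W$ is orthogonal, that is, $\veps\eta=1$. Then the
family (M) is present. By Statement \ref{weyl}, $\ker\pi$ is generated by the
minors of $\beta_1$ of size $s=\dim W+1$. These are the values of $[M_s^X]_s$,
and $s>|a'|\ge a'(s)$.

Suppose that $W$ is symplectic. Then the family (P) is present, and $\ker\pi$ is
generated by the Pfaffians of $\beta_1$ of size $2s=\dim W+2$. These are the
values of $[P_s^X]_s$, and $s>|b'|\ge b'(s)$.

In both cases \eqref{pull} gives the first inclusion in \eqref{goal}.

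\emph{Step 3.} By the induction hypothesis and Lemma \ref{ess}, the ideal
$\mathcal J$ is generated by the traces and by the values of $\Theta(XX^*)$,
where $\Theta$ runs over the essential forms for $\Ob'$. A form $\Theta$ with
$2s$ arguments defines a $G(W)$-equivariant map
$$A\T W^{\T2s}\to\mathcal J,\qquad g\T w\mapsto g\cdot\Theta(XX^*)(w).$$
Since $G(W)$ is reductive, $\mathcal J^{G(W)}$ is spanned by the invariant
multiples of the traces and by the images of the spaces
$(A\T W^{\T2s})^{G(W)}$.

By Statement \ref{weyl}, the $A^{G(W)}$-module $(A\T W^{\T2s})^{G(W)}$ is
generated by tensor products, in any order, of vectors $Xv$, $v\in V$, and of
copies of the canonical invariant tensor in $W\T W$. The image of such a
generator is an iterated contraction of $\Theta$, evaluated on vectors of the
form $Xv$. By Lemma \ref{contr}, modulo the traces this is a combination of
values of essential forms on such vectors. By \eqref{pull} these values lie in
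$\pi(J(\Ob))$. The traces lie there by \eqref{key}.

Thus $\mathcal J^{G(W)}\subset A\cdot\pi(J(\Ob))$. Applying the Reynolds
operator, we obtain the second inclusion in \eqref{goal}.
\end{proof}

\section{Consequences for self-adjoint operators}
In this section $\eta=1$. The numbers $a_j$ are the column lengths of the Jordan
type. If $\veps=-1$, they are even and $b_j=a_j/2$.

For $\veps=1$ the equations (T) and (M) hold on the whole ${\rm GL}_m$-class, by
the proof of Lemma \ref{vanish}. So Theorem \ref{main} shows that \emph{the
scheme-theoretic intersection of the closure of any nilpotent
${\rm GL}_m$-class with the space of symmetric matrices is reduced}.

Choose an orthogonal decomposition $V=\bigoplus_jV_j$ with $\dim V_j=a_j$. Let
$\Ob_c$ be the orbit of the operator acting on $V_j$ by a scalar $c_j$, where
the $c_j$ are pairwise distinct.

\begin{cor}\label{flat}
The leading forms of the polynomials vanishing on $\Ob_c$ span $I(\Ob)$. In
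particular, there is an isomorphism of $G$-modules
$$\C[\ov\Ob]\simeq\C\Bigl[G\Big/\prod\nolimits_jG(V_j)\Bigr].$$
\end{cor}
\begin{proof}
Let $\mathfrak a$ be the ideal spanned by the leading forms. It contains the
traces. On $\Ob_c$ the series
$$\prod_j(z-c_j)^{\min(s,a_j)}M_s(z)$$
is a polynomial in $z$. For $i\ge1$ its coefficient of $z^{-i}$ is
$[M_s]_{a(s)+i}$ plus terms of lower degree in $T$. So the equations (M) lie in
$\mathfrak a$. The same argument with $b$ in place of $a$ applies to (P). By
Theorem \ref{main}, $I(\Ob)\subset\mathfrak a$.

The zero set of $\mathfrak a$ is $G$-stable and has dimension
$$\dim\Ob_c=\tfrac12\Bigl(m^2-\sum\nolimits_ja_j^2\Bigr).$$
This equals $\dim\Ob$, which is half the dimension of the ${\rm GL}_m$-class
\cite{KR}. So the zero set is not contained in $\ov\Ob\setminus\Ob$, and hence it
contains $\Ob$. Thus $\mathfrak a=I(\Ob)$. The last claim follows because
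$\Ob_c$ is closed and $G$ is reductive.
\end{proof}

The principal component of a jet scheme is the closure of the set of jets at
smooth points. Ghorpade, Jonov and Sethuraman \cite{GJS} asked for which
varieties its Hilbert series is a power of the Hilbert series of the base. For
generic determinantal varieties this property was conjectured by Chen and Zuo
and recently proved by Xu and Zuo \cite{XZ}. We obtain it for the other two
classical families.

\begin{cor}\label{jets}
Let $Y$ be the variety of symmetric $l\times l$ matrices of rank at most $r$, or
of skew $l\times l$ matrices of rank at most $r$ with $r$ even. Let $Y_n$ be the
principal component of its jet scheme over $\C[t]/t^n$. Then
$\C[Y_n]\simeq\C[Y]^{\T n}$ as graded ${\rm GL}_l$-modules.
\end{cor}
\begin{proof}
Let $U$ be an $r$-dimensional orthogonal or symplectic space respectively. The
Gram map $U^l\to Y$ is surjective and generically smooth. So the jets of $U^l$
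map dominantly to $Y_n$.

Take $V=U\T\C[t]/t^n$ and $T_0=t$ as in \eqref{normal}. For
$(y_1,\ld,y_l)\in V^l$ the number $(T_0^ky_i,y_j)$ is the coefficient of
$t^{n-1-k}$ in the Gram matrix. Hence $\C[Y_n]$ is the subalgebra of $\C[V^l]$
generated by these functions. By Statement \ref{weyl} it is the image of
$(\C[\ov\Ob]\T\C[V^l])^G$ under evaluation at $T_0$. This evaluation is
injective on invariants.

Here $a_0=\ld=a_{n-1}=r$. By Corollary \ref{flat} and Frobenius reciprocity,
$$\C[Y_n]\simeq\C[(U^{\oplus n})^l]^{G(U)^n}=\C[Y]^{\T n}.$$
These isomorphisms commute with ${\rm GL}_l$, and so preserve the degree.
\end{proof}

\section{Discussion of examples}
For the minimal orbit of $\mathfrak o_m$ the theorem gives $T^2=0$ and the
$4\times4$ Pfaffians of $T$. For the minimal orbit of $\mathfrak{sp}_m$ it gives
$T^2=0$ and the $2\times2$ minors. These are Kostant's quadrics.

For the subregular orbit of $\mathfrak o_{2k+1}$ we have $|b|=k-1$, and the form
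$[P_k]_k$ gives the $2k\times2k$ Pfaffians of $T$. For the subregular orbit of
$\mathfrak{sp}_{2k}$ the form $[M_1]_{2k-1}$ gives $T^{2k-2}=0$. These are the
covariants found in \cite{B}.

Pfaffians are needed even in the symplectic Lie algebra. Consider the Jordan
type $(3,3,2)$ in $\mathfrak g=\mathfrak{sp}_8$. Here $a=(3,3,2)$ and $b=(3,1)$.
The equations (T) and (M) generate the same ideal as $\tr T^2$ and the entries
of $T^3$. The equations (P) add the $4\times4$ Pfaffians of $\beta_2$. So
$$I(\Ob)=\bigl(\tr T^2,\ T^3,\ \Pf_4\beta_2\bigr).$$
Evaluation at a generic diagonal $T$ shows that the span of these Pfaffians
contains the fourth fundamental representation. The degree four part of the
ideal $(\tr T^2,T^3)$ is a quotient of
$S^2\mathfrak g\oplus(\mathfrak g\T\mathfrak g)$. Since $\mathfrak g=S^2V$, this
module involves only Young diagrams with at most two rows. Hence the Pfaffians
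cannot be omitted.

\begin{thebibliography}{99}
\bibitem{B} A.~Broer, \emph{Line bundles on the cotangent bundle of the flag
variety}, Invent. Math. 113 (1993), 1--20.
\bibitem{DP} C.~De Concini, C.~Procesi, \emph{Symmetric functions, conjugacy
classes and the flag variety}, Invent. Math. 64 (1981), 203--219.
\bibitem{ES} D.~Eisenbud, D.~Saltman, \emph{Rank varieties of matrices}, in:
Commutative algebra (Berkeley, 1987), Springer, 1989.
\bibitem{FF1} B.~Feigin, E.~Feigin, \emph{$Q$-characters of the tensor products
in $\slt$-case}, Mosc. Math. J. 2 (2002).
\bibitem{FF2} B.~Feigin, E.~Feigin, \emph{Integrable $\widehat{\slt}$-modules as
infinite tensor products}, arXiv preprint, 2002.
\bibitem{FL} B.~Feigin, S.~Loktev, \emph{On generalized Kostka polynomials and
quantum Verlinde rule}, arXiv:math/9812093.
\bibitem{F} E.~Feigin, \emph{Schubert varieties and the fusion products. The
general case}, arXiv preprint, November 2003.
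\bibitem{GJS} S.~Ghorpade, B.~Jonov, B.~Sethuraman, \emph{Hilbert series of
certain jet schemes of determinantal varieties}, arXiv:1210.3841.
\bibitem{JS} B.~Johnson, E.~Sommers, \emph{Equations for some nilpotent
varieties}, Int. Math. Res. Not. (2020).
\bibitem{Kac} V.~Kac, \emph{Infinite dimensional Lie algebras}, 3rd ed.,
Cambridge University Press, 1990.
\bibitem{KaP} V.~Kac, D.~Peterson, \emph{Spin and wedge representations of
infinite-dimensional Lie algebras and groups}, Proc. Nat. Acad. Sci. USA 78
(1981), 3308--3312.
\bibitem{Ke} R.~Kedem, \emph{Fusion products, cohomology of ${\rm GL}_N$ flag
manifolds, and Kostka polynomials}, Int. Math. Res. Not. (2004).
\bibitem{Ko} B.~Kostant, \emph{Lie group representations on polynomial rings},
Amer. J. Math. 85 (1963), 327--404.
\bibitem{KR} B.~Kostant, S.~Rallis, \emph{Orbits and representations associated
with symmetric spaces}, Amer. J. Math. 93 (1971), 753--809.
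\bibitem{KP} H.~Kraft, C.~Procesi, \emph{On the geometry of conjugacy classes in
classical groups}, Comment. Math. Helv. 57 (1982), 539--602.
\bibitem{LLM} V.~Lakshmibai, P.~Littelmann, P.~Magyar, \emph{Standard monomial
theory for Bott--Samelson varieties}, Compositio Math. 130 (2002), 293--318.
\bibitem{N} K.~Naoi, \emph{Fusion products of Kirillov--Reshetikhin modules and
the $X=M$ conjecture}, Adv. Math. 231 (2012).
\bibitem{O} T.~Ohta, \emph{The singularities of the closures of nilpotent orbits
in certain symmetric pairs}, T\^ohoku Math. J. 38 (1986), 441--468.
\bibitem{T} T.~Tanisaki, \emph{Defining ideals of the closures of the conjugacy
classes and representations of the Weyl groups}, T\^ohoku Math. J. 34 (1982),
575--585.
\bibitem{Tr} M.~Trevisiol, \emph{Normality of closure of orthogonal nilpotent
symmetric orbits}, arXiv preprint, 2021.
\bibitem{We} H.~Weyl, \emph{The classical groups}, Princeton University Press,
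1946.
\bibitem{W1} J.~Weyman, \emph{The equations of conjugacy classes of nilpotent
matrices}, Invent. Math. 98 (1989), 229--245.
\bibitem{W2} J.~Weyman, \emph{Cohomology of vector bundles and syzygies},
Cambridge University Press, 2003.
\bibitem{XZ} Y.~Xu, H.~Zuo, \emph{Hilbert series of jet schemes of determinantal
varieties}, arXiv:2611.40141.
\end{thebibliography}
\end{document}
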